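\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{R}^{N\times n}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bxi}{\boldsymbol{\xi}}
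\newcommand{\loc}{\mathrm{loc}}

\title{\bf The sharp growth condition for partial regularity\\ of convex and anisotropic quasiconvex integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the growth conditions under which minimizers of
\[
\F(\bu):=\int_\Omega f(x,D\bu)\dd x,\qquad \bu:\Omega\subset\R^n\to\R^N,
\]
are of class $C^{1,\alpha}$ on an open set of full measure. For nondegenerate convex integrands with $(p,q)$-growth and H\"older coefficients, the exact condition is $\frac1p-\frac1q\le\frac1{n-1}$, whatever $N$ and the H\"older exponent are. When it fails, there is a scalar minimizer which is unbounded on every open set. For general growth between $\varphi$ and a doubling $\psi$, the condition is the embedding $W^{1,\varphi}\subset L^\psi$ in dimension $n-1$. The same condition governs strongly quasiconvex integrands comparable to an anisotropic convex function. For convex integrands with $p>n-1$ and Lipschitz boundary data, no restriction on the growth from above is needed.
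\end{abstract}

\section{Introduction}

This paper concerns minimizers of the functional
\begin{equation}\label{functional}
\F(\bu,\Omega):=\int_\Omega f(x,D\bu)\dd x,
\end{equation}
where $\Omega\subset\R^n$ is open, $\bu:\Omega\to\R^N$, $n\ge2$ and $N\ge1$. We ask how far apart the lower and the upper growth of $f$ may be if every minimizer is to be of class $C^1$ on an open set of full measure. For convex integrands such that
\begin{equation}\label{pq}
\nu|\bP|^p-L\le f(x,\bP)\le L(1+|\bP|^q),\qquad 1\le p\le q<\infty,
\end{equation}
we show that the exact condition is
\begin{equation}\label{gap}
\frac1p-\frac1q\le\frac1{n-1}.
\end{equation}
It involves neither the H\"older exponent of the coefficients nor the behaviour of the second derivatives of $f$ at infinity. When \eqref{gap} fails, a scalar minimizer of a smooth, autonomous, strictly convex functional can be unbounded on every open set. We prove both statements for general growth (Theorems~\ref{thm:main} and~\ref{thm:counter}), and we also treat quasiconvex integrands with anisotropic growth.

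\subsection{Literature Review}

Partial regularity for strongly quasiconvex integrals with $p$-growth is due to Evans \cite{Evans} and Acerbi \& Fusco \cite{AF87}. Diening, Lengeler, Stroffolini \& Verde \cite{DLSV} replaced the power by an $N$-function. Goodrich, Scilla \& Stroffolini \cite{GSS}, whose paper is our starting point, obtained partial H\"older continuity in that setting for VMO coefficients. Singularities do occur \cite{SY,GT26}, and under $p$-growth the singular set has recently been shown to have dimension less than $n$ \cite{DKMS}. In these regularity results $f$ is controlled on both sides by a single function of $|\bP|$.

The theory with different lower and upper bounds was founded by Marcellini \cite{Mar89,Mar91}. Examples of Giaquinta \cite{Gia}, Marcellini \cite{Mar91} and Hong \cite{Hong} exhibit scalar minimizers which are unbounded along a line, for exponents violating \eqref{gap}. These examples leave partial regularity open. In the opposite direction, Hirsch \& Sch\"affner \cite{HS} proved that scalar minimizers are locally bounded under \eqref{gap}, and Cianchi \& Sch\"affner \cite{CS} found the Orlicz version of this result. Their proofs use truncations. For systems, minimizers may be unbounded even when $p=q=2$, see \cite{SY}.

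For systems, Acerbi \& Fusco \cite{AF94} proved partial regularity for integrands modelled on sums of powers of the partial derivatives. For autonomous convex integrands without this structure, partial regularity has been obtained in the following ranges:
\begin{itemize}
\item $2\le p\le q<\min\{p+1,\frac{np}{n-1}\}$, by Passarelli di Napoli \& Siepe \cite{PS};
\item $\frac qp<1+\frac2n$, by Bildhauer \& Fuchs \cite{BF};
\item $p\ge2$, $n\ge3$ and $\frac qp<1+\frac2{n-1}$, by Sch\"affner \cite{Sch}.
\end{itemize}
The last two results assume two-sided bounds on $D^2f$. De Filippis, Koch \& Kristensen \cite{DKK} obtain higher differentiability in a wider range under a further structural condition. For relaxed minimizers of quasiconvex integrals, see Schmidt \cite{Schmidt} and Gmeineder \& Kristensen \cite{GK}, who reach $q<\min\{p+1,\frac{np}{n-1}\}$. For $p\ge2$ the range \eqref{gap} is strictly larger than the three ranges listed above. For instance, when $p=2$, the bound of \cite{Sch} is $q<4$ in dimension $3$ and $q<10/3$ in dimension $4$. Condition \eqref{gap} allows every $q$ in the first case and $q\le6$ in the second.

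For coefficients which are H\"older continuous with exponent $\beta$, the threshold for higher integrability and for Schauder theory is $\frac qp=1+\frac\beta n$, see \cite{ELM,DM}. Beyond it one meets the Lavrentiev phenomenon and fractal singular sets \cite{ELM,FMM,BDS}. Partial regularity for double phase functionals is studied in \cite{JO}. Our result shows that this threshold plays no role in the partial regularity of convex integrals. To our knowledge, neither the sufficiency nor the necessity of \eqref{gap} for partial regularity of vectorial minimizers was known.

\subsection{Strategy of the proof}

In the convex case we make no attempt to prove that $D\bu\in L^q_{\loc}$, or to estimate the stress $\bS=Df(x,D\bu)$ by a power of $|D\bu|$. Instead we put the stress into the excess, which is equivalent to the mean value of
\[
\big(\bS-Df(x,\bA)\big)\cdot(D\bu-\bA),
\]
plus a power of the radius. Minimality makes this quantity locally integrable (Lemma~\ref{lem:EL}). Here we use the idea, found in Degiovanni \& Marzocchi \cite{DeMa}, of varying $\bu$ towards a more regular competitor; see also \cite{CKP} for the role of convex duality. Where $D\bu$ is far from $\bA$, this quantity dominates $|\bS|$. Hence the system can be linearized with no information on the growth of $f$.

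The upper growth then enters the Caccioppoli inequality only through the term $\psi(K|\bu-\bl||D\eta|)$, where $\bl$ is affine and $\eta$ is a cut-off function (Lemma~\ref{lem:cacc}). We choose $\eta$ so that $D\eta$ is supported on hyperplanes on which $\bu$ has small energy. This device goes back to \cite{FM}, and it is the source of the dimension $n-1$ in \cite{BS,HS,CS}. On such hyperplanes the Sobolev inequality bounds the non-quadratic part of the term by the power $1+\frac1{n-1}$ of the excess (Lemma~\ref{lem:cutoff}). This part therefore disappears in a blow-up argument of the type used in \cite{Evans,AF87}, even in the borderline case.

For the counterexample we force the singularities through the boundary datum, as in \cite{ELM,FMM}. The integrand grows like $\psi$ in the direction $x_n$ only. The datum is independent of $x_n$, has finite energy, and does not belong to $L^\psi$ on any open set. Every competitor with finite energy inherits this last property.

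\subsection{Assumptions and statement of the main results}

By a \emph{Young function} we mean a convex function $\varphi:[0,\infty)\to[0,\infty)$ which vanishes only at $0$. We write $\varphi\in\Delta_2$ if $\varphi(2t)\le c\varphi(t)$ for some $c$ and all $t\geq 0$. For two Young functions $\varphi$ and $\psi$ we consider the following embedding condition:
\begin{enumerate}[label=(E),ref=(E)]
\item\label{E} if $v\in W^{1,1}(\R^{n-1})$ has compact support and $\int\varphi(|Dv|)<\infty$, then $\int\psi(\varepsilon|v|)<\infty$ for some $\varepsilon>0$.
\end{enumerate}
For $\varphi(t)=t^p$ and $\psi(t)=t^q$, condition \ref{E} is equivalent to \eqref{gap}. For general Young functions it is characterized explicitly in \cite{Cia}.

Let $f:\Omega\times\M\to\R$, and let $Df$, $D^2f$ denote derivatives in the second variable. We fix an open set $\U\subset\M$ on which $f$ is nondegenerate. The main case is $\U=\M$. We assume:
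\begin{enumerate}[label=(F\arabic*),ref=(F\arabic*)]
\item\label{F1} $f$ and $Df$ are continuous on $\Omega\times\M$;
\item\label{F2} \emph{growth:} for some $L\ge1$ and all $(x,\bP)$,
\[
\varphi(|\bP|/L)-L\le f(x,\bP)\le\psi(L|\bP|)+L;
\]
\item\label{F3} $D^2f$ exists and is continuous on $\Omega\times\U$, and there is $\beta\in(0,1]$ such that $x\mapsto Df(x,\bA)$ is $\beta$-H\"older continuous, uniformly on compact subsets of $\Omega\times\U$.
\end{enumerate}
We also assume one of the following two conditions.
\begin{enumerate}[label=(F\arabic*),ref=(F\arabic*),start=4]
\item\label{F4} \emph{Convexity:} $f(x,\cdot)$ is convex, and $D^2f$ is positive definite on $\Omega\times\U$.
\item\label{F5} \emph{Strong quasiconvexity with anisotropic growth:} there are a convex function $G:\M\to[0,\infty)$, with $G(\mathbf0)=0$ and $G(2\bP)\le L(1+G(\bP))$, and a modulus of continuity $\omega$, such that
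\[
L^{-1}G(\bP)-L\le f(x,\bP)\le L(1+G(\bP)),\qquad |f(x,\bP)-f(y,\bP)|\le\omega(|x-y|)(1+G(\bP)).
\]
Moreover $f(x,\cdot)$ is quasiconvex, and for $(x,\bA)$ in any given compact subset of $\Omega\times\U$ we have, with a uniform $\nu>0$ and $V(t):=\min\{t,t^2\}$,
\[
\int_{\R^n}\big[f(x,\bA+D\bxi(y))-f(x,\bA)\big]\dd y\ge\nu\int_{\R^n}V(|D\bxi|)\dd y\qquad\text{for all }\bxi\in C_0^\infty(\R^n,\R^N).
\]
\end{enumerate}

A map $\bu\in W^{1,1}_{\loc}(\Omega,\R^N)$ is a \emph{local minimizer} if $f(\cdot,D\bu)\in L^1_{\loc}(\Omega)$ and $\F(\bu,O)\le\F(\bv,O)$ for every open $O\Subset\Omega$ and every $\bv\in\bu+W^{1,1}_0(O,\R^N)$. No relaxation is involved.

\begin{theorem}\label{thm:main}
Assume \ref{E} and \ref{F1}--\ref{F3}, and suppose that one of the following holds:
\begin{enumerate}[label=\rm(\alph*)]
\item \ref{F4} holds, $\psi\in\Delta_2$, and $\bu$ is a local minimizer of \eqref{functional};
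\item \ref{F4} holds, $\Omega$ is bounded, and $\bu$ minimizes \eqref{functional} in $\bg+W_0^{1,1}(\Omega,\R^N)$ for a Lipschitz map $\bg$;
\item \ref{F5} holds and $\bu$ is a local minimizer of \eqref{functional}.
\end{enumerate}
Then there is an open set $\Omega_0\subset\Omega$ such that
\[
\bu\in C^{1,\alpha}_{\loc}(\Omega_0,\R^N)\ \text{ for every }\alpha\in(0,\beta),\qquad\text{and}\qquad \big|\{x\in\Omega\setminus\Omega_0:\ D\bu(x)\in\U\}\big|=0 .
\]
In particular, $|\Omega\setminus\Omega_0|=0$ if $\U=\M$.
\end{theorem}

Condition \ref{E} cannot be weakened.

\begin{theorem}\label{thm:counter}
Let $\varphi(t)/t\to\infty$ as $t\to\infty$, let $\varphi(t)\le\psi(ct)+c$ for some $c>0$ and all $t$, and suppose that \ref{E} fails. Then for every $N\ge1$ there is an autonomous integrand $f\in C^\infty(\M)$ which satisfies \ref{F1}--\ref{F4} with $\U=\M$ and has the following property. In every bounded open set $\Omega\subset\R^n$ there is a local minimizer of \eqref{functional} which is essentially unbounded on every nonempty open subset of $\Omega$. If $\varphi,\psi\in\Delta_2$, then $f$ also satisfies \ref{F5}.
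\end{theorem}

\begin{corollary}\label{cor:pq}
Fix $n\ge2$, $N\ge1$, $\beta\in(0,1]$ and $1\le p\le q<\infty$. Consider all integrands which satisfy \eqref{pq} for some $\nu,L>0$, together with \ref{F1}, \ref{F3} and \ref{F4} for $\U=\M$. All their local minimizers are of class $C^1$ on an open set of full measure if and only if \eqref{gap} holds.
\end{corollary}

\begin{corollary}\label{cor:nogrowth}
Let $\Omega$ be bounded, and let $f$ satisfy \ref{F1}, \ref{F3} and \ref{F4} with $\U=\M$. Suppose that $f(x,\bP)$ is bounded for bounded $\bP$, and that $f(x,\bP)\ge\nu|\bP|^p-L$ with $\nu>0$ and $p>n-1$, or $p=1$ if $n=2$. Then every minimizer with Lipschitz boundary data is locally of class $C^{1,\alpha}$, for all $\alpha<\beta$, on an open set of full measure.
\end{corollary}

\begin{remark}
Corollary~\ref{cor:pq} applies to the double phase integrand $(1+|\bP|^2)^{p/2}+a(x)(1+|\bP|^2)^{q/2}$, with $p>1$ and any bounded H\"older coefficient $a\ge0$. If $n=2$, or if $n=3$ and $p\ge2$, every $q$ is allowed. Corollary~\ref{cor:nogrowth} applies to $(1+|\bP|^2)^{p/2}+h(\bP)$ for $p>n-1$ and any nonnegative convex $h\in C^2$, however fast and anisotropic its growth is.

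The scope of the results is limited in three ways. First, unlike \cite{GSS}, we do not consider dependence on $\bu$ or VMO coefficients. Second, we give no dimension estimate for the singular set. Third, the boundary datum in Theorem~\ref{thm:counter} is rough, and we do not know whether \ref{E} is necessary in case~(b).
\end{remark}

\section{Preliminaries and basic results}

We put $d:=n-1$. The open cube with centre $x_0$ and side $2\varrho$ is $Q_\varrho(x_0)$, and $Q_\varrho:=Q_\varrho(0)$. Mean values over a set $S$ are written $(v)_S$ or $\fint_S v$.

\subsection{Some standard tools}

For $Q=(-1,1)^k$ let $Ig(x):=\int_Q|g(y)||x-y|^{1-k}\dd y$. If $v\in W^{1,1}(Q)$ and $S\subset Q$ has measure at least $|Q|/2$, then
\begin{equation}\label{riesz}
|v-(v)_S|\le c(k)\,I(Dv)\quad\text{a.e. in }Q .
\end{equation}
Moreover, $I:L^s(Q)\to L^t(Q)$ is bounded whenever $0\le\frac1s-\frac1t<\frac1k$. See \cite[Lemmas 7.12 and 7.16]{GilT}.

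Let $\mathcal A$ be a constant bilinear form on $\M$ which satisfies the strong Legendre--Hadamard condition. If $\bz\in W^{1,2}(Q_1,\R^N)$ solves $\operatorname{div}(\mathcal AD\bz)=0$, then $\bz$ is smooth and
\begin{equation}\label{harm}
\sup_{Q_{1/2}}\big(|D\bz|^2+|D^2\bz|^2\big)\le c\fint_{Q_1}|D\bz|^2\dd x,
\end{equation}
where $c$ depends only on $n$, $N$, $|\mathcal A|$ and the ellipticity constant \cite[Chapter 10]{Giusti}. We also need \cite[Lemma~6.1]{Giusti}.

\begin{lemma}\label{lem:iter}
Let $\chi:[\tau,2\tau]\to[0,\infty)$ be bounded and let $\theta\in(0,1)$. If $\chi(r)\le\theta\chi(s)+B(s-r)^{-2}$ whenever $\tau\le r<s\le2\tau$, then $\chi(\tau)\le c(\theta)B\tau^{-2}$.
\end{lemma}

\subsection{Young functions and the embedding condition}

A Young function satisfies $\varphi(st)\le s\varphi(t)$ for $s\in[0,1]$, and $\varphi(t)\ge\varphi(1)t$ for $t\ge1$. Neither \ref{E} nor the $\Delta_2$-condition changes if we replace $\varphi$ and $\psi$ by $\varphi(\cdot/L)$ and $\psi(L\,\cdot)$. In the proof of Theorem~\ref{thm:main} we therefore assume that
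\begin{equation}\label{growth}
\varphi(|\bP|)-L\le f(x,\bP)\le\psi(|\bP|)+L .
\end{equation}
We shall use the nondecreasing function
\[
\Psi(t):=t^2\quad\text{if }0\le t\le1,\qquad\Psi(t):=1+\psi(t)\quad\text{if }t>1 .
\]
Note that $V\le c\Psi$. The following quantitative form of \ref{E} contains the gain on which the whole proof depends: the factor $h^{-1/d}$ is large when $h$ is small.

\begin{lemma}\label{lem:sob}
Assume \ref{E}. There is $c_1=c_1(n,\varphi,\psi)>0$ with the following property. If $v\in W^{1,1}((-1,1)^d)$ is nonnegative, $0<h\le1$ and
\[
|\{v>0\}|+\int_{(-1,1)^d}\varphi(|Dv|)\dd y\le h,
\]
then
\[
\int_{(-1/2,1/2)^d}\psi\big(c_1h^{-1/d}v\big)\dd y\le h .
\]
\end{lemma}

\begin{proof}
Let $B\subset\R^d$ be the ball of measure $1$ centred at $0$. We claim that there is $c_0>0$ such that
\begin{equation}\label{unif}
\int\psi(c_0w)\le1
\end{equation}
for all nonnegative $w\in W^{1,1}(\R^d)$ which vanish outside $B$ and satisfy $\int\varphi(|Dw|)\le1$. Otherwise there are such functions $w_j$ with $\int\psi(4^{-j}w_j)>1$, $j\ge1$. They are bounded in $W^{1,1}$, so $w:=\sum_j2^{-j}w_j$ belongs to $W^{1,1}$, and $\int\varphi(|Dw|)\le1$ by convexity. For every $\varepsilon>0$ and all large $j$ we have
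\[
\int\psi(\varepsilon w)\ge\int\psi(\varepsilon2^j\,4^{-j}w_j)\ge\varepsilon2^j .
\]
This contradicts \ref{E} and proves the claim.

The function $v$ vanishes on at least half of $(-1,1)^d$. Hence \eqref{riesz} and Jensen's inequality give $\int\varphi(v/c)\le\int\varphi(|Dv|)$ with $c=c(d)$. Fix $\zeta\in C_0^\infty((-1,1)^d;[0,1])$ equal to $1$ on $(-\frac12,\frac12)^d$. For a small $c_2=c_2(d)>0$, the function $\hat v:=c_2\zeta v$ satisfies $|D\hat v|\le\frac12|Dv|+\frac12v/c$. Consequently $\int\varphi(|D\hat v|)\le h$ and $|\{\hat v>0\}|\le h$.

Let $\hat v^*$ be the symmetric decreasing rearrangement of $\hat v$. By the P\'olya--Szeg\H o inequality \cite{BZ}, $\int\varphi(|D\hat v^*|)\le h$. Thus \eqref{unif} applies to $w(y):=h^{-1/d}\hat v^*(h^{1/d}y)$ and yields $\int\psi(c_0h^{-1/d}\hat v)\le h$. Take $c_1:=c_0c_2$.
\end{proof}

\subsection{Cut-off functions adapted to a Sobolev map}

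\begin{lemma}\label{lem:cutoff}
Assume \ref{E}. Let $\bw\in W^{1,1}(Q_1,\R^N)$ be such that
\[
h(\bw):=\int_{Q_1}\Big(\min\{1,|\bw|^2\}+\varphi\big(\tfrac12|D\bw|\big)\mathbf 1_{\{|D\bw|>1\}}\Big)\dd x<\infty .
\]
Let $0<r<s\le\frac12$ and $\Lambda:=2\sqrt n/(s-r)$. There is a Lipschitz function $\eta:\R^n\to[0,1]$, equal to $1$ on $Q_r$ and to $0$ outside $Q_s$, such that:
\begin{enumerate}[label=\rm(\roman*)]
\item $\psi(K|\bw||D\eta|)\in L^1(Q_1)$ for every $K>0$;
\item for every $K\ge1$ there are $h_0,C>0$, depending only on $n,\varphi,\psi,K$ and $s-r$, such that $h(\bw)\le h_0$ implies
\[
\int_{Q_1}\Psi(K|\bw||D\eta|)\dd x\le K^2\Lambda^2\int_{Q_s}\min\{1,|\bw|^2\}\dd x+C\,h(\bw)^{1+\frac1d}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $h(\bw)>0$. For $i=1,\dots,n$ and $|t|<\frac12$, put $S_{i,t}:=Q_1\cap\{x_i=t\}$ and $S'_{i,t}:=Q_{1/2}\cap\{x_i=t\}$. Let $h_i(t)$ be the integral over $S_{i,t}$ of the integrand defining $h(\bw)$. For almost every $t$ we have $h_i(t)<\infty$, and $\bw$ restricts to a $W^{1,1}$ map on $S_{i,t}$. For such $t$ and $T>0$, the function
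\[
v_T:=\tfrac12(|\bw|-T)_+
\]
has tangential gradient of modulus at most $\frac12|D\bw|\mathbf 1_{\{|\bw|>T\}}$.

As $T\to\infty$, the quantity $|\{v_T>0\}|+\int\varphi(|Dv_T|)$, computed on $S_{i,t}$, tends to $0$. Since $|\bw|\le2v_T+T$, Lemma~\ref{lem:sob} shows that
\[
J_{i,K}(t):=\int_{S'_{i,t}}\psi(K|\bw|)<\infty\qquad\text{for }K=1,2,\dots
\]
Choose $b_K$ so large that $|\{t:J_{i,K}(t)>b_K\}|\le2^{-K}(s-r)/4$ for every $i$. Call $t$ \emph{$i$-good} if it is as above and
\[
h_i(t)\le\frac{4h(\bw)}{s-r},\qquad J_{i,K}(t)\le b_K\quad\text{for all }K .
\]
The sets $T_i^+$ and $T_i^-$ of $i$-good points in $(r,s)$ and $(-s,-r)$ each have measure at least $(s-r)/2$. Define
\[
\eta_i(t):=\int_{-\infty}^t\Big(\frac{\mathbf 1_{T_i^-}}{|T_i^-|}-\frac{\mathbf 1_{T_i^+}}{|T_i^+|}\Big),\qquad\eta(x):=\prod_{i=1}^n\eta_i(x_i).
\]
Then $|D\eta|\le\Lambda$. Up to a null set, $\{D\eta\ne0\}$ is contained in the union of the slices $S'_{i,t}$ with $t\in T_i^+\cup T_i^-$. This proves (i).

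To prove (ii), put $t_0:=1/(K\Lambda)<1$. On $\{|\bw|\le t_0\}$ we have $\Psi(K|\bw||D\eta|)\le K^2\Lambda^2\min\{1,|\bw|^2\}$, which gives the first term. Set $v:=v_{t_0/2}$. On $\{|\bw|>t_0\}$ we have $K\Lambda|\bw|>1$ and $|\bw|\le4v$, so that
\[
\Psi(K|\bw||D\eta|)\le\big(1+\psi(1)^{-1}\big)\psi(4K\Lambda v).
\]
On a good slice $S_{i,t}$,
\[
|\{v>0\}|+\int\varphi(|Dv|)\le\big(1+\varphi(1)\big)\frac{4h_i(t)}{t_0^2}+h_i(t)\le C'h(\bw)=:h' .
\]
If $h_0$ is small, then $h'\le1$ and $4K\Lambda\le c_1h'^{-1/d}$. Lemma~\ref{lem:sob} and convexity now give
\[
\int_{S'_{i,t}}\psi(4K\Lambda v)\le4K\Lambda c_1^{-1}\,h'^{\,1+\frac1d}.
\]
Integrating in $t$ and summing over $i$, we obtain (ii).
\end{proof}

\section{Partial regularity for functionals}

In Sections~\ref{sec:excess}--\ref{sec:proof} the hypotheses of Theorem~\ref{thm:main} are in force. The conclusion is local, so we fix a cube $U=Q_R(\bar x)$ with $Q_{4R}(\bar x)\Subset\Omega$. We also fix a compact set $\K\subset\U$, and $\delta\in(0,1]$ such that the closed $\delta$-neighbourhood of $\K$ lies in $\U$. Constants $c\ge1$ may depend on the data and on $U,\K,\delta$. They are uniform for $x\in\overline U$ and $\bA\in\K$.

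\subsection{The excess density}\label{sec:excess}

We introduce the weight
\[
W(x,\bP):=\begin{cases}1+|\bP|+|f(x,\bP)|+|Df(x,\bP)|+|Df(x,\bP)\cdot\bP|&\text{in cases (a) and (b)},\\ 1+|\bP|+G(\bP)&\text{in case (c)}.\end{cases}
\]
In case (c), the convexity and doubling of $G$ give
\begin{equation}\label{Gsub}
G(t\bP+\bX)\le L\big(1+G(\bP)+G(\bX)\big)\qquad\text{for }t\in[0,1].
\end{equation}
A quasiconvex function is convex in each entry, so in this case
\[
|Df(x,\bP)|\le c\max_{|\bX|\le1}|f(x,\bP+\bX)|\le c(1+G(\bP)).
\]
In all cases, therefore,
\begin{equation}\label{Wbound}
1+|\bP|+\varphi(|\bP|)+|f(x,\bP)|+|Df(x,\bP)|\le cW(x,\bP).
\end{equation}

For $\bA\in\K$ we define the \emph{excess density} and the Taylor remainder by
\[
e_\bA(x,\bP):=\min\{1,|\bP-\bA|^2\}\,W(x,\bP),\qquad H_\bA(x,\bX):=f(x,\bA+\bX)-f(x,\bA)-Df(x,\bA)\cdot\bX .
\]
We often omit the variable $x$. Since $W$ is continuous and $W\ge1$, we obtain from \eqref{Wbound}
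\begin{align}
|\bP-\bA|^2\le e_\bA(\bP)&\le c|\bP-\bA|^2&&\text{if }|\bP-\bA|\le\delta,\label{near}\\
W(\bP)+\varphi\big(\tfrac12|\bP-\bA|\big)&\le c\,e_\bA(\bP)&&\text{if }|\bP-\bA|>\delta.\label{far}
\end{align}
In particular $V(|\bP-\bA|)\le ce_\bA(\bP)$ and $W\le c(1+e_\bA)$. The latter bound gives
\begin{equation}\label{shift}
e_{\bA'}(\bP)\le c\big(e_\bA(\bP)+|\bA-\bA'|^2\big)\qquad\text{for }\bA,\bA'\in\K .
\end{equation}
Using Taylor's formula for $|\bX|\le\delta$, and \eqref{Wbound} or \eqref{growth} for $|\bX|>\delta$, we also find
\begin{equation}\label{Hbound}
|H_\bA(x,\bX)|\le c\,e_\bA(x,\bA+\bX),\qquad|H_\bA(x,\bX)|\le c\,\Psi(c|\bX|).
\end{equation}
Finally, $D^2f$ satisfies the strong Legendre--Hadamard condition uniformly on $\overline U\times\K$. This is clear under \ref{F4}. Under \ref{F5} it follows by testing with $t\bxi$ and letting $t\to0$.

In the convex case, the excess density is equivalent to
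\[
M_\bA(x,\bP):=\big(Df(x,\bP)-Df(x,\bA)\big)\cdot(\bP-\bA).
\]

\begin{lemma}\label{lem:M}
Assume \ref{F4}. Then $c^{-1}e_\bA\le M_\bA\le c\,e_\bA$, and for all $\bP,\bX\in\M$,
\begin{equation}\label{fenchel}
\big(Df(x,\bP)-Df(x,\bA)\big)\cdot\bX\le M_\bA(x,\bP)+H_\bA(x,\bX).
\end{equation}
\end{lemma}

\begin{proof}
The function $H_\bA(x,\cdot)$ is convex and nonnegative, and
\[
H_\bA(x,\bX)\ge H_\bA(x,\bP-\bA)+\big(Df(x,\bP)-Df(x,\bA)\big)\cdot\bX-M_\bA(x,\bP).
\]
This gives \eqref{fenchel}. With $\bX=\mathbf0$ it also gives $H_\bA(x,\bP-\bA)\le M_\bA(x,\bP)$.

If $|\bP-\bA|\le\delta$, both $M_\bA$ and $H_\bA(x,\bP-\bA)$ are comparable to $|\bP-\bA|^2$, and so is $e_\bA$. Now let $|\bP-\bA|>\delta$. Clearly $M_\bA\le cW\le ce_\bA$. By convexity, $H_\bA(x,\bP-\bA)\ge c^{-1}|\bP-\bA|$, and hence $1+|\bP|+|f(x,\bP)|\le cM_\bA$. Maximizing over $|\bX|=1$ in \eqref{fenchel}, we get $|Df(x,\bP)|\le M_\bA+c\le cM_\bA$. Lastly,
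\[
Df(x,\bP)\cdot\bP=M_\bA+Df(x,\bP)\cdot\bA+Df(x,\bA)\cdot(\bP-\bA).
\]
Thus $e_\bA\le W\le cM_\bA$.
\end{proof}

\subsection{The Euler--Lagrange system and the energy inequality}

We write $\bS:=Df(\cdot,D\bu)$. A Lipschitz function $\eta:U\to[0,1]$ with compact support is called \emph{admissible} if $\psi(K|\bu||D\eta|)\in L^1$ for every $K>0$. By the convexity of $\psi$, we may replace $\bu$ in this definition by $\bu-\bl$ for any affine map $\bl$.

\begin{lemma}\label{lem:EL}
We have $W(\cdot,D\bu)\in L^1_{\loc}(U)$ and
\begin{equation}\label{EL}
\int_U\bS\cdot D\bxi\dd x=0\qquad\text{for all }\bxi\in C_0^\infty(U,\R^N).
\end{equation}
In cases {\rm(a)} and {\rm(b)}, if $\eta$ is admissible and $\bl$ is affine, then $\bS\cdot D(\eta(\bu-\bl))\in L^1(U)$ and
\begin{equation}\label{energy}
\int_U\bS\cdot D\big(\eta(\bu-\bl)\big)\dd x\le0 .
\end{equation}
\end{lemma}

\begin{proof}
In case (c), the integrability follows from \ref{F5}. Equation \eqref{EL} follows by dominated convergence from \eqref{Gsub} and \eqref{Wbound}. We turn to cases (a) and (b).

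\emph{Step 1: a regular competitor.} We find a bounded open set $O\supset U$ such that $\bu$ minimizes $\F(\cdot,O)$ in $\bu+W^{1,1}_0(O,\R^N)$, and a map $\bv$ in this class such that
\[
\F(\bv,O)<\infty,\qquad D\bv\in L^\infty(U).
\]
In case (b), take $O=\Omega$ and $\bv=\bg$. In case (a), take $O=Q_{4R}(\bar x)$. After rescaling, Lemma~\ref{lem:cutoff}(i) with $r=\frac14$ and $s=\frac12$ provides a Lipschitz function $\zeta:O\to[0,1]$ with compact support, equal to $1$ on $U$, such that $\psi(K|\bu||D\zeta|)\in L^1(O)$ for all $K$. Choose an integer $k\ge1$ such that $\psi(2t)\le2^k\psi(t)$ for all $t$. Then $\psi(t/s)\le2^ks^{-k}\psi(t)$ for $s\in(0,1]$. The map $\bv:=(1-\zeta^k)\bu$ vanishes on $U$. On $\{\zeta>0\}$,
\[
D\bv=(1-\zeta^k)D\bu+\zeta^k\Big(-\frac k\zeta\,\bu\otimes D\zeta\Big),
\]
while $D\bv=D\bu$ a.e.\ on $\{\zeta=0\}$. Convexity and \eqref{growth} give
\[
f(x,D\bv)\le(1-\zeta^k)f(x,D\bu)+2^k\psi(k|\bu||D\zeta|)+L\in L^1(O).
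\]

\emph{Step 2: a variational inequality.} Let $\bz\in W_0^{1,1}(O,\R^N)$ satisfy $\F(\bu+t_0\bz,O)<\infty$ for some $t_0>0$. As $t$ decreases from $t_0$ to $0$, the quotients $t^{-1}[f(x,D\bu+tD\bz)-f(x,D\bu)]$ decrease to $\bS\cdot D\bz$. They are integrable, and their integrals are nonnegative by minimality. By monotone convergence,
\begin{equation}\label{VI}
\bS\cdot D\bz\in L^1(O),\qquad\int_O\bS\cdot D\bz\dd x\ge0 .
\end{equation}

Apply this to $\bz=\bv-\bu$ and to $\bz=\bv-\bu+\bxi$, where $\bxi\in C_0^\infty(U,\R^N)$. In both cases $t_0=1$ is allowed. It follows that $\bS\cdot D(\bv-\bu)$ and $\bS\cdot D\bxi$ are integrable. Moreover, the linear functional $\bxi\mapsto\int\bS\cdot D\bxi$ is bounded from below, so it vanishes. This is \eqref{EL}. Choosing $\bxi$ equal to an arbitrary linear map on a given compact subset of $U$, we see that $\bS\in L^1_{\loc}(U)$. Then
\[
\bS\cdot D\bu=\bS\cdot D\bv-\bS\cdot D(\bv-\bu)\in L^1_{\loc}(U).
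\]
Hence $W(\cdot,D\bu)\in L^1_{\loc}(U)$.

\emph{Step 3: the energy inequality.} For $\varepsilon\in(0,1]$ let $\bz:=\varepsilon(\bv-\bu)-\eta(\bu-\bl)$. Then
\[
D\Big(\bu+\frac{\bz}2\Big)=\Big(1-\frac\varepsilon2-\frac\eta2\Big)D\bu+\frac\varepsilon2\Big(D\bv-\frac1\varepsilon(\bu-\bl)\otimes D\eta\Big)+\frac\eta2D\bl .
\]
This is a convex combination of three fields with finite energy. For the second field, note that it equals $D\bv$ outside the support of $\eta$, that $D\bv$ is bounded on $U$, and that $\eta$ is admissible. By \eqref{VI}, $\bS\cdot D(\eta(\bu-\bl))$ is integrable and
\[
\int_U\bS\cdot D\big(\eta(\bu-\bl)\big)\dd x\le\varepsilon\int_O\bS\cdot D(\bv-\bu)\dd x .
\]
Letting $\varepsilon\to0$ gives \eqref{energy}.
\end{proof}

\subsection{The Caccioppoli inequality}

\begin{lemma}\label{lem:cacc}
There are $\theta\in(0,1)$, $K,c\ge1$ and $\varrho_0>0$ with the following property. Let $Q_\varrho(x_0)\Subset U$ with $\varrho\le\varrho_0$, let $\bl$ be affine with $D\bl=\bA\in\K$, and let $\eta$ be admissible with support in $Q_\varrho(x_0)$. Then
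\begin{equation}\label{cacc}
\int_{\{\eta=1\}}e_\bA(D\bu)\dd x\le\theta\int_{\{\eta>0\}}e_\bA(D\bu)\dd x+c\int_U\Psi\big(K|\bu-\bl||D\eta|\big)\dd x+c\varrho^{n+2\beta}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\bxi:=\eta(\bu-\bl)$ and $\bY:=(\bu-\bl)\otimes D\eta$, so that $D\bxi=\eta(D\bu-\bA)+\bY$. Recall that $\bY=\mathbf0$ a.e.\ outside $\{0<\eta<1\}$. Let $\kappa\in(0,1)$. Since $\int Df(x_0,\bA)\cdot D\bxi=0$, assumption \ref{F3} and Young's inequality give
\begin{equation}\label{freeze}
\Big|\int Df(x,\bA)\cdot D\bxi\dd x\Big|\le c\varrho^\beta\int|D\bxi|\dd x\le\kappa\int V(|D\bxi|)\dd x+c_\kappa\varrho^{n+2\beta},
\end{equation}
provided that $c\varrho_0^\beta\le\kappa$.

\emph{Cases} (a) \emph{and} (b). By \eqref{energy},
\[
\int\eta M_\bA(x,D\bu)\dd x\le-\int Df(x,\bA)\cdot D\bxi\dd x-\int\big(\bS-Df(x,\bA)\big)\cdot\bY\dd x .
\]
For the first term on the right we use \eqref{freeze} and the bound
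\[
V(|D\bxi|)\le c\,e_\bA(D\bu)\mathbf 1_{\{\eta>0\}}+c\Psi(|\bY|).
\]
For the second we use \eqref{fenchel} with $\bX=-\bY/\kappa$, and then \eqref{Hbound}:
\[
-\big(\bS-Df(x,\bA)\big)\cdot\bY\le\kappa M_\bA(x,D\bu)\mathbf 1_{\{\eta>0\}}+c\Psi(c|\bY|/\kappa).
\]
With Lemma~\ref{lem:M} we arrive at
\[
\int_{\{\eta=1\}}e_\bA(D\bu)\dd x\le c\kappa\int_{\{\eta>0\}}e_\bA(D\bu)\dd x+c\int\Psi(c|\bY|/\kappa)\dd x+c_\kappa\varrho^{n+2\beta},
\]
where $c$ does not depend on $\kappa$. Choosing $\kappa=1/(2c)$ proves \eqref{cacc} with $\theta=\frac12$.

\emph{Case} (c). Here $e_\bA$ does not depend on $x$. For all $\bX,\bX'\in\M$ and $t\in[0,1]$ we have
\begin{equation}\label{esub}
e_\bA(\bA+t\bX+\bX')\le c\big(e_\bA(\bA+\bX)+\Psi(|\bX'|)\big).
\end{equation}
Indeed, if $|\bX|,|\bX'|\le1$, the left-hand side is at most $c(|\bX|^2+|\bX'|^2)$. Otherwise the bracket on the right is at least $1$, and we use \eqref{Gsub} together with $W\le c(1+e_\bA)$ and $G\le c(1+\psi(|\cdot|))$.

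In particular $G(D\bxi)\in L^1$. If $\bxi_j$ are mollifications of $\bxi$, then the functions $G(D\bxi_j)$ are equi-integrable by Jensen's inequality. The quasiconvexity inequality in \ref{F5} therefore extends to $\bxi$:
\[
\int H_\bA(x_0,D\bxi)\dd x\ge\nu\int V(|D\bxi|)\dd x .
\]
We also have two pointwise bounds,
\[
H_\bA(x_0,\bX)\ge c^{-1}e_\bA(\bA+\bX)-cV(|\bX|),\qquad|H_\bA(x,\bX)-H_\bA(x_0,\bX)|\le\tilde\omega(\varrho)\,e_\bA(\bA+\bX)
\]
for $x\in Q_\varrho(x_0)$, where $\tilde\omega$ is a modulus of continuity. They follow from Taylor's formula and \ref{F3} if $|\bX|\le\delta$, and from \ref{F1} and \ref{F5} if $|\bX|>\delta$. Combining the last two displays, we obtain for small $\varrho_0$
\begin{equation}\label{garding}
\int e_\bA(\bA+D\bxi)\dd x\le c\int H_\bA(x,D\bxi)\dd x .
\end{equation}

Set $\mathcal R:=\int_{\{0<\eta<1\}}e_\bA(D\bu)\dd x+\int\Psi(|\bY|)\dd x$. Since $D\bxi=D\bu-\bA$ a.e.\ on $\{\eta=1\}$, estimates \eqref{Hbound} and \eqref{esub} give
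\[
\int H_\bA(x,D\bxi)\dd x\le\int_{\{\eta>0\}}H_\bA(x,D\bu-\bA)\dd x+c\mathcal R .
\]
Comparing $\bu$ with $\bu-\bxi$, and using \eqref{Hbound}, \eqref{esub} and \eqref{freeze}, we get
\begin{align*}
\int_{\{\eta>0\}}H_\bA(x,D\bu-\bA)\dd x&\le\int_{\{\eta>0\}}H_\bA\big(x,(1-\eta)(D\bu-\bA)-\bY\big)\dd x+\Big|\int Df(x,\bA)\cdot D\bxi\dd x\Big|\\
&\le c\mathcal R+c\kappa\int e_\bA(\bA+D\bxi)\dd x+c_\kappa\varrho^{n+2\beta}.
\end{align*}
For small $\kappa$, the middle term is absorbed in the left-hand side of \eqref{garding}. Hence
\[
\int_{\{\eta=1\}}e_\bA(D\bu)\dd x\le\tilde c\,\mathcal R+c\varrho^{n+2\beta}.
\]
Adding $\tilde c\int_{\{\eta=1\}}e_\bA(D\bu)$ to both sides yields \eqref{cacc} with $\theta=\tilde c/(\tilde c+1)$.
\end{proof}

\subsection{Excess decay estimate}

Fix $\gamma\in(0,\beta)$ and a compact set $\K'$ contained in the interior of $\K$. For $Q_\varrho(x_0)\Subset U$ and $\bA\in\K$ we define the \emph{excess functional}
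\[
\Phi(x_0,\varrho,\bA):=\fint_{Q_\varrho(x_0)}e_\bA(x,D\bu)\dd x+\varrho^{2\gamma}.
\]

\begin{lemma}\label{lem:decay}
There is a constant $C_*$ such that for every $\tau\in(0,\frac14)$ there is $\varepsilon>0$ with the following property. If $Q_\varrho(x_0)\Subset U$, $\bA\in\K'$ and $\Phi(x_0,\varrho,\bA)\le\varepsilon$, then some $\bA'\in\K$ satisfies
\begin{equation}\label{decay}
|\bA'-\bA|^2\le C_*\Phi(x_0,\varrho,\bA),\qquad\Phi(x_0,\tau\varrho,\bA')\le C_*\tau^{2\gamma}\Phi(x_0,\varrho,\bA).
\end{equation}
\end{lemma}

\begin{proof}
The constant $C_*$ will be chosen at the end. Suppose that the assertion fails for some $\tau$. Then there are cubes $Q_{\varrho_k}(x_k)\Subset U$ and matrices $\bA_k\in\K'$ such that
\[
\lambda_k^2:=\Phi(x_k,\varrho_k,\bA_k)\to0,
\]
and for which no $\bA'\in\K$ satisfies \eqref{decay}. Note that $\varrho_k\to0$ and $\varrho_k^\beta/\lambda_k\le\varrho_k^{\beta-\gamma}\to0$. We may assume that $x_k\to x_*\in\overline U$ and $\bA_k\to\bA_*$, and we pass to further subsequences without comment. Below, the constants $c$ depend neither on $\tau$ nor on these sequences. For $y\in Q_1$ put
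\[
\bu_k(y):=\frac{\bu(x_k+\varrho_ky)}{\varrho_k},\qquad\bz_k(y):=\frac{\bu_k(y)-(\bu_k)_{Q_1}-\bA_ky}{\lambda_k}.
\]
In integrals over $Q_1$, the variable $x$ stands for $x_k+\varrho_ky$.

\emph{Step 1: linearization.} Let $E_k:=\{y\in Q_1:|D\bu_k-\bA_k|>\delta\}$, and split $D\bz_k=\mathbf G_k+\mathbf B_k$, where $\mathbf B_k:=D\bz_k\mathbf 1_{E_k}$. By \eqref{Wbound}, \eqref{near} and \eqref{far},
\begin{equation}\label{split}
\fint_{Q_1}|\mathbf G_k|^2\dd y\le1,\qquad\int_{Q_1}|\mathbf B_k|\dd y\le c\lambda_k,\qquad\int_{E_k}\big(1+|Df(x,D\bu_k)|\big)\dd y\le c\lambda_k^2 .
\end{equation}
Hence there is $\bz\in W^{1,2}(Q_1,\R^N)$ such that $\bz_k\to\bz$ in $L^1$ and almost everywhere, $\mathbf G_k\rightharpoonup D\bz$ in $L^2$, and $\fint_{Q_1}|D\bz|^2\le1$. For $\bxi\in C_0^\infty(Q_1,\R^N)$, equation \eqref{EL}, assumption \ref{F3} and \eqref{split} give
\[
\Big|\int_{Q_1}\Big(\int_0^1D^2f(x,\bA_k+t\lambda_k\mathbf G_k)\dd t\Big)[\mathbf G_k,D\bxi]\dd y\Big|\le c\Big(\frac{\varrho_k^\beta}{\lambda_k}+\lambda_k\Big)\|D\bxi\|_\infty\to0 .
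\]
The inner integral is uniformly bounded and converges in measure to $\mathcal A:=D^2f(x_*,\bA_*)$. Therefore $\operatorname{div}(\mathcal AD\bz)=0$. Let $\bl(y):=\bz(0)+D\bz(0)y$. By \eqref{harm},
\begin{equation}\label{taylor}
|D\bz(0)|\le c,\qquad\int_{Q_{2\tau}}|\bz-\bl|^2\dd y\le c\tau^{n+4}.
\end{equation}
Define
\[
\bA_k':=\bA_k+\lambda_kD\bz(0),\qquad\bw_k:=\lambda_k(\bz_k-\bl).
\]
Then $\bA_k'\in\K$ for large $k$, and $\bw_k$ is the difference between $\bu_k$ and an affine map with gradient $\bA'_k$. By \eqref{shift},
\begin{equation}\label{total}
\int_{Q_1}e_{\bA_k'}(D\bu_k)\dd y\le c\lambda_k^2 .
\end{equation}

\emph{Step 2: convergence of the lower order term.} We claim that
\begin{equation}\label{strong}
\lambda_k^{-2}\min\{1,|\bw_k|^2\}=\min\{\lambda_k^{-2},|\bz_k-\bl|^2\}\longrightarrow|\bz-\bl|^2\qquad\text{in }L^1(Q_1).
\end{equation}
Convergence holds almost everywhere, so it suffices to check equi-integrability. Fix $t\in(1,\frac n{n-1})$. By \eqref{riesz}, the left-hand side is at most
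\[
c\Big(|\bl|^2+(I\mathbf G_k)^2+\min\{\lambda_k^{-2},(I\mathbf B_k)^2\}\Big)\le c\Big(|\bl|^2+(I\mathbf G_k)^2+\lambda_k^{t-2}(I\mathbf B_k)^t\Big).
\]
By \eqref{split}, the functions $I\mathbf G_k$ are bounded in $L^s$ for some $s>2$, and the last term has integral at most $c\lambda_k^{2t-2}\to0$. This proves \eqref{strong}. Together with \eqref{far} and \eqref{total}, it shows that the quantity introduced in Lemma~\ref{lem:cutoff} satisfies
\begin{equation}\label{hk}
h(\bw_k)=O(\lambda_k^2).
\end{equation}

\emph{Step 3: the limiting Caccioppoli inequality.} By \eqref{total}, the function
\[
\chi(r):=\limsup_{k\to\infty}\lambda_k^{-2}\int_{Q_r}e_{\bA_k'}(D\bu_k)\dd y
\]
is bounded. Fix $\tau\le r<s\le2\tau$, and let $\eta_k$ be the function given by Lemma~\ref{lem:cutoff} for $\bw_k$. Scaled back to $Q_{\varrho_k}(x_k)$, it is admissible by part (i) of that lemma. For large $k$, Lemma~\ref{lem:cacc} and Lemma~\ref{lem:cutoff}(ii) therefore give
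\[
\int_{Q_r}e_{\bA_k'}(D\bu_k)\dd y\le\theta\int_{Q_s}e_{\bA_k'}(D\bu_k)\dd y+\frac c{(s-r)^2}\int_{Q_s}\min\{1,|\bw_k|^2\}\dd y+C\,h(\bw_k)^{1+\frac1d}+c\varrho_k^{2\beta}.
\]
Here $C$ depends on $s-r$ but not on $k$. By \eqref{hk}, the last two terms are $o(\lambda_k^2)$. Dividing by $\lambda_k^2$ and using \eqref{strong} and \eqref{taylor}, we obtain
\[
\chi(r)\le\theta\chi(s)+\frac{c\,\tau^{n+4}}{(s-r)^2}.
\]
Lemma~\ref{lem:iter} yields $\chi(\tau)\le c\tau^{n+2}$. Consequently
\[
\limsup_{k\to\infty}\frac{\Phi(x_k,\tau\varrho_k,\bA_k')}{\lambda_k^2}\le c\tau^2+\tau^{2\gamma}\le(c+1)\tau^{2\gamma},\qquad|\bA_k'-\bA_k|^2\le c\lambda_k^2 .
\]
If $C_*>c+1$, then $\bA_k'$ satisfies \eqref{decay} for large $k$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\Omega_0$ be the set of points $x\in\Omega$ such that $\bu$ is of class $C^1$ near $x$ and $D\bu(x)\in\U$. This set is open. By Lemma~\ref{lem:EL}, $W(\cdot,D\bu)\in L^1_{\loc}(\Omega)$. Let $x_0$ be a Lebesgue point of both $D\bu$ and $W(\cdot,D\bu)$, with Lebesgue values $\bA_0\in\U$ and $W_0$. This description covers almost every point of $\{D\bu\in\U\}$ and every point of $\Omega_0$. It therefore suffices to show that, for each $\alpha\in(0,\beta)$, the map $\bu$ is of class $C^{1,\alpha}$ near $x_0$.

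Choose the cube $U$ so that it contains $x_0$. Let $\K'$ and $\K$ be the closed balls with centre $\bA_0$ and radii $b$ and $2b$, where $b>0$ is so small that $\K\subset\U$. Fix $\gamma\in(\alpha,\beta)$. With $C_*$ as in Lemma~\ref{lem:decay}, choose $\tau\in(0,\frac14)$ such that $C_*\tau^{2\gamma}\le\tau^{2\alpha}$, and let $\varepsilon$ be the corresponding threshold. Finally choose $\varepsilon_1\in(0,\varepsilon]$ such that $(C_*\varepsilon_1)^{1/2}\le b(1-\tau^\alpha)$.

Since
\[
e_{\bA_0}(x,D\bu)\le|W(x,D\bu)-W_0|+W_0|D\bu-\bA_0|,
\]
we have $\Phi(x_0,\varrho,\bA_0)<\varepsilon_1$ for some small $\varrho$. By the absolute continuity of the integral, $\Phi(x,\varrho,\bA_0)<\varepsilon_1$ for all $x$ in a neighbourhood of $x_0$. For each such $x$, Lemma~\ref{lem:decay} produces inductively matrices $\bA_j$ with
\[
\Phi(x,\tau^j\varrho,\bA_j)\le\tau^{2\alpha j}\varepsilon_1,\qquad|\bA_{j+1}-\bA_j|\le(C_*\varepsilon_1)^{1/2}\tau^{\alpha j}.
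\]
The choice of $\varepsilon_1$ keeps all the $\bA_j$ in $\K'$, so the induction never stops. By \eqref{near} and \eqref{far},
\[
\fint_{Q_{\tau^j\varrho}(x)}|D\bu-\bA_j|\dd y\le c\,\tau^{\alpha j}\qquad\text{for all }j\ge0,
\]
uniformly in $x$. Campanato's characterization of H\"older continuity \cite[Chapter~2]{Giusti} shows that $D\bu\in C^{0,\alpha}$ near $x_0$. \qed

\section{Minimizers which are nowhere bounded}

\subsection{Proof of Theorem~\ref{thm:counter}}

Write $x=(x',x_n)\in\R^d\times\R$, and let $\bP_n$ be the last column of $\bP$. Let $\rho$ be an even, nonnegative, smooth mollifier of integral one, supported in the unit ball of $\M$. Define
\[
G(\bP):=\varphi(|\bP|)+\psi(|\bP_n|),\qquad f(\bP):=(\rho*G)(\bP)+\sqrt{1+|\bP|^2}.
\]
Then $f$ is smooth and convex, $D^2f$ is positive definite, and
\begin{equation}\label{fG}
G(\bP)\le f(\bP)\le\varphi(|\bP|+1)+\psi(|\bP_n|+1)+1+|\bP| .
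\end{equation}
Since $\varphi(t)\le\psi(ct)+c$, the integrand $f$ satisfies \ref{F1}--\ref{F4} for a suitable $L$. If $\varphi,\psi\in\Delta_2$, then $G$ is doubling and $f\le c(1+G)$. Moreover $H_\bA(\bX)\ge\nu V(|\bX|)$, locally uniformly in $\bA$, as in the proof of Lemma~\ref{lem:M}. So \ref{F5} holds in this case.

Because \ref{E} fails, there is a compactly supported $v\in W^{1,1}(\R^d)$, $v\ge0$, such that $\int\varphi(|Dv|)<\infty$ and $\int\psi(\varepsilon v)=\infty$ for every $\varepsilon>0$. By the compactness of its support, there is a point such that $\psi(\varepsilon v)$ is integrable on no neighbourhood of that point, for any $\varepsilon>0$. We may assume that this point is the origin. Let $(a_j)_{j\ge1}$ be dense in $\R^d$, and put
\[
g(x'):=\sum_{j\ge1}2^{-j-1}v(x'-a_j).
\]
Then $g\in W^{1,1}(\R^d)$, and $\int\varphi(2|Dg|)\le\int\varphi(|Dv|)<\infty$ by convexity. Since all the terms of the series are nonnegative,
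\begin{equation}\label{nowhere}
\int_{O'}\psi(\varepsilon g)\dd x'=\infty\qquad\text{for every nonempty open }O'\subset\R^d\text{ and every }\varepsilon>0 .
\end{equation}

Let $\bg(x):=(g(x'),0,\dots,0)$. As $D_n\bg=\mathbf0$, estimate \eqref{fG} gives $\F(\bg,\Omega)<\infty$. The integrand is convex and superlinear, so the direct method provides a minimizer $\bu$ in $\bg+W_0^{1,1}(\Omega,\R^N)$. It is in particular a local minimizer.

Extend $\bu-\bg$ by zero outside $\Omega$, and let $r:=\operatorname{diam}\Omega$. Integrating along lines parallel to the $x_n$-axis and using Jensen's inequality, we find
\[
\int_\Omega\psi\Big(\frac{|\bu-\bg|}r\Big)\dd x\le\int_\Omega\psi(|D_n\bu|)\dd x\le\F(\bu,\Omega)<\infty .
\]
Suppose that $\bu$ is essentially bounded on a cube $Q\subset\Omega$. Then
\[
\psi\Big(\frac{|\bg|}{2r}\Big)\le\frac12\psi\Big(\frac{|\bu|}r\Big)+\frac12\psi\Big(\frac{|\bu-\bg|}r\Big)\in L^1(Q),
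\]
which contradicts \eqref{nowhere}. \qed

\begin{remark}
Let $p>1$ and $\frac1p-\frac1q>\frac1{n-1}$. The same proof applies to the real analytic integrand
\[
f(\bP)=(1+|\bP|^2)^{p/2}+(1+|\bP_n|^2)^{q/2},
\]
with $v(x')=|x'|^{-(n-1)/q}$ near the origin. This is a nondegenerate version of the integrands in \cite{Gia,Mar91,Hong}. If $q\ge2$, it satisfies
\[
\nu(1+|\bP|^2)^{\frac{p-2}2}|\bX|^2\le D^2f(\bP)[\bX,\bX]\le L(1+|\bP|^2)^{\frac{q-2}2}|\bX|^2 .
\]
For $q\ge2$, condition \eqref{gap} is thus also sharp under the two-sided Hessian bounds used in \cite{BF,Sch}. For $q<2$ the upper Hessian bound is a real restriction, and for $p$ close to $1$ the result of \cite{BF} is not contained in ours.
\end{remark}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:pq}]
If \eqref{gap} holds, the Sobolev embedding in $\R^{n-1}$ gives \ref{E} for $\varphi(t)=t^p$ and $\psi(t)=t^q$, and Theorem~\ref{thm:main}(a) applies. If \eqref{gap} fails, choose $p'>p$ such that $\frac1{p'}-\frac1q>\frac1{n-1}$. The function $|x'|^{-(n-1)/q}$, cut off away from the origin, violates \ref{E} for $\varphi(t)=t^{p'}$ and $\psi(t)=t^q$. The integrand given by Theorem~\ref{thm:counter} satisfies \eqref{pq} and has a local minimizer which is nowhere locally bounded.
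\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nogrowth}]
The function
\[
\psi(t):=t+\sup\big\{f(x,t\bP)-f(x,\mathbf0):\ x\in\Omega,\ |\bP|\le1\big\}
\]
is finite and convex, and it vanishes only at $0$. Condition \ref{F2} holds with this $\psi$ and $\varphi(t)=t^p$. Under the assumption on $p$, functions in $W^{1,p}(\R^{n-1})$ are bounded, so \ref{E} holds. The conclusion follows from Theorem~\ref{thm:main}(b).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AF87} E.~Acerbi, N.~Fusco, A regularity theorem for minimizers of quasiconvex integrals, \emph{Arch. Ration. Mech. Anal.} 99 (1987), 261--281.

\bibitem{AF94} E.~Acerbi, N.~Fusco, Partial regularity under anisotropic $(p,q)$ growth conditions, \emph{J. Differential Equations} 107 (1994), 46--67.

\bibitem{BDS} A.~Kh.~Balci, L.~Diening, M.~Surnachev, New examples on Lavrentiev gap using fractals, \emph{Calc. Var. Partial Differential Equations} 59 (2020).

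\bibitem{BS} P.~Bella, M.~Sch\"affner, On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth, \emph{Anal. PDE} 13 (2020), 2241--2257.

\bibitem{BF} M.~Bildhauer, M.~Fuchs, Partial regularity for variational integrals with $(s,\mu,q)$-growth, \emph{Calc. Var. Partial Differential Equations} 13 (2001), 537--560.

\bibitem{BZ} J.~E.~Brothers, W.~P.~Ziemer, Minimal rearrangements of Sobolev functions, \emph{J. Reine Angew. Math.} 384 (1988), 153--179.

\bibitem{CKP} M.~Carozza, J.~Kristensen, A.~Passarelli di Napoli, On the validity of the Euler--Lagrange system, \emph{Commun. Pure Appl. Anal.} 14 (2015), 51--62.

\bibitem{Cia} A.~Cianchi, A sharp embedding theorem for Orlicz--Sobolev spaces, \emph{Indiana Univ. Math. J.} 45 (1996), 39--65.

\bibitem{CS} A.~Cianchi, M.~Sch\"affner, Local boundedness of minimizers under unbalanced Orlicz growth conditions, \emph{J. Differential Equations} 401 (2024).

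\bibitem{DKK} C.~De Filippis, L.~Koch, J.~Kristensen, Quantified Legendreness and the regularity of minima, \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{DKMS} C.~De Filippis, J.~Kristensen, G.~Mingione, A.~Strong, The singular set of minima of multiple integrals, arXiv:2609.11546.

\bibitem{DM} C.~De Filippis, G.~Mingione, The sharp growth rate in nonuniformly elliptic Schauder theory, \emph{Duke Math. J.} 174 (2025).

\bibitem{DeMa} M.~Degiovanni, M.~Marzocchi, On the Euler--Lagrange equation for functionals of the calculus of variations without upper growth conditions, \emph{SIAM J. Control Optim.} 48 (2009), 2857--2870.

\bibitem{DLSV} L.~Diening, D.~Lengeler, B.~Stroffolini, A.~Verde, Partial regularity for minimizers of quasi-convex functionals with general growth, \emph{SIAM J. Math. Anal.} 44 (2012), 3594--3616.

\bibitem{ELM} L.~Esposito, F.~Leonetti, G.~Mingione, Sharp regularity for functionals with $(p,q)$ growth, \emph{J. Differential Equations} 204 (2004), 5--55.

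\bibitem{Evans} L.~C.~Evans, Quasiconvexity and partial regularity in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 95 (1986), 227--252.

\bibitem{FM} I.~Fonseca, J.~Mal\'y, Relaxation of multiple integrals below the growth exponent, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997), 309--338.

\bibitem{FMM} I.~Fonseca, J.~Mal\'y, G.~Mingione, Scalar minimizers with fractal singular sets, \emph{Arch. Ration. Mech. Anal.} 172 (2004), 295--307.

\bibitem{Gia} M.~Giaquinta, Growth conditions and regularity, a counterexample, \emph{Manuscripta Math.} 59 (1987), 245--248.

\bibitem{GilT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Giusti} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{GK} F.~Gmeineder, J.~Kristensen, Quasiconvex functionals of $(p,q)$-growth and the partial regularity of relaxed minimizers, arXiv:2209.01613.

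\bibitem{GSS} C.~S.~Goodrich, G.~Scilla, B.~Stroffolini, Partial regularity for minimizers of discontinuous quasiconvex integrals with general growth, arXiv:2101.09472.

\bibitem{GT26} A.~Guerra, R.~Tione, A singular minimizer of a smooth strongly polyconvex functional in two dimensions, arXiv:2609.32404.

\bibitem{HS} J.~Hirsch, M.~Sch\"affner, Growth conditions and regularity, an optimal local boundedness result, \emph{Commun. Contemp. Math.} 23 (2021), 2050029.

\bibitem{Hong} M.-C.~Hong, Some remarks on the minimizers of variational integrals with non standard growth conditions, \emph{Boll. Un. Mat. Ital. A} (7) 6 (1992), 91--101.

\bibitem{JO} S.~Jeong, J.~Ok, Double phase quasiconvex functionals and their partial regularity theory, arXiv:2603.19696.

\bibitem{Mar89} P.~Marcellini, Regularity of minimizers of integrals of the calculus of variations with non standard growth conditions, \emph{Arch. Ration. Mech. Anal.} 105 (1989), 267--284.

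\bibitem{Mar91} P.~Marcellini, Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions, \emph{J. Differential Equations} 90 (1991), 1--30.

\bibitem{PS} A.~Passarelli di Napoli, F.~Siepe, A regularity result for a class of anisotropic systems, \emph{Rend. Istit. Mat. Univ. Trieste} 28 (1996), 13--31.

\bibitem{Sch} M.~Sch\"affner, Higher integrability for variational integrals with non-standard growth, \emph{Calc. Var. Partial Differential Equations} 60 (2021).

\bibitem{Schmidt} T.~Schmidt, Regularity of relaxed minimizers of quasiconvex variational integrals with $(p,q)$-growth, \emph{Arch. Ration. Mech. Anal.} 193 (2009), 311--337.

\bibitem{SY} V.~\v Sver\'ak, X.~Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002), 15269--15276.

\end{thebibliography}

\end{document}
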